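\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nx}[1]{\|#1\|_{\X^0}}
\newcommand{\sect}[1]{\bigskip\centerline{#1}\nopagebreak\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\begin{center}
{\bf CONDITION R AND THE DIEDERICH--FORN\AE SS INDEX\\
OF PSEUDOCONVEX DOMAINS IN $\pmb{\mathbb{C}^2}$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent Abstract: \ Liu and Straube ([\ref{LS}]) proved that
Diederich--Forn\ae ss index one is sufficient for global regularity of the
$\bar\partial$-Neumann problem in $\mathbb{C}^2$. We prove that it is also
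necessary, even for Condition~R, whenever the set of points of infinite type
has Hausdorff dimension less than three. The same holds when this set is a Levi
flat patch with proper leaves and finitely many complex tangencies in its
boundary. When its dimension is at most two, the critical Sobolev exponent of
the Bergman projection is $DF/(1-DF)$.

\sect{1. INTRODUCTION}

Many sufficient conditions are known for Sobolev estimates in the
$\bar\partial$-Neumann problem on a smooth bounded pseudoconvex domain. Boas
and Straube ([\ref{BS93}]) used vector fields that commute approximately with
$\bar\partial$. Straube and Sucheston ([\ref{SS}]) constructed such fields on
certain Levi flat patches in the boundary. A second line of work
([\ref{K99}], [\ref{BC}], [\ref{Ha}]) starts from the Diederich--Forn\ae ss
index. It led to the theorem of Liu and Straube ([\ref{LS}]) that in
$\mathbb{C}^2$, index one implies estimates of all orders. See [\ref{St25}]
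for a survey.

Far less is known about necessity. Following work of Kiselman ([\ref{Ki}]),
Barrett ([\ref{Ba}]) showed that Sobolev estimates fail on the worm domains.
Christ ([\ref{Ch}]) then showed that these domains also violate Condition~R:
the Bergman projection does not preserve $C^\infty(\overline\Omega)$. His proof
combines Barrett's theorem with a priori estimates at high Sobolev levels,
obtained for each Fourier mode of the rotational symmetry. We know of no
earlier geometric characterization of Condition~R on a class of domains that is
free of symmetry and contains both regular and irregular members.

This paper gives such a characterization in $\mathbb{C}^2$. Suppose that the
set $K$ of points of infinite type has Hausdorff dimension less than three, or
that it is a Levi flat patch as in [\ref{SS}], with leaves that are proper but
not necessarily closed. Then Condition~R, Sobolev estimates of all orders, and
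index one are equivalent (Theorem~\ref{main}). If $\dim K\le2$, we also
determine the critical Sobolev exponent (Corollary~\ref{sharp}).

Section~2 introduces a family of real second order operators on the boundary
that encodes the index. The results are stated in section~3, and section~4
contains the estimates. In section~5, we show that the Bergman projection is
governed by a member of this family, supplemented by a nonlocal term. As in
[\ref{Ch}], we reduce to the boundary and conjugate by powers of an elliptic
operator. The new point is that the resulting operators satisfy a maximum
principle. At a critical value of the parameter, the Hahn--Banach theorem
therefore yields a positive measure that annihilates the range. We show in
section~6 that this measure is too singular to be compatible with Condition~R.
No a priori estimate beyond the critical level is needed. The size of $K$ and
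the Levi foliation enter only in section~7. Our use of the Hahn--Banach theorem
is modeled on Sullivan's foliation cycles ([\ref{Su}]), which were brought into
this subject in [\ref{SS}]. The measures are relatives of Garnett's harmonic
measures ([\ref{Ga}]) and of Sibony's Levi currents ([\ref{Si}]).

\sect{2. THE D'ANGELO FORM AND TWO INDICES}

Throughout, $\Omega$ is a bounded pseudoconvex domain in $\mathbb{C}^2$ with
$C^\infty$ boundary $M$ and defining function $\rho$. We write $P$ for the
Bergman projection, $N_1$ for the $\bar\partial$-Neumann operator on
$(0,1)$-forms, $K$ for the set of points of infinite type, and $\dim$ for
Hausdorff dimension. The Diederich--Forn\ae ss index $DF(\Omega)$ is the
supremum of the $\eta\in(0,1)$ such that $-(-\rho)^\eta$ is strictly
plurisubharmonic on $\Omega$ for some $\rho$. The Steinness index $S(\Omega)$
is the infimum of the $\eta>1$ such that $\rho^\eta$ is strictly
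plurisubharmonic outside $\overline\Omega$, near $M$, for some $\rho$
([\ref{Y19}]).

With $\rho_j=\partial\rho/\partial z_j$, set
\[
L=\rho_2\frac{\partial}{\partial z_1}-\rho_1\frac{\partial}{\partial z_2},\qquad
L_n=\frac{1}{|\rho_1|^2+|\rho_2|^2}\sum_j\overline{\rho_j}\frac{\partial}{\partial z_j},
\qquad T=i(L_n-\bar L_n).
\]
The Levi form is $\lambda=\partial\rho([L,\bar L])\ge0$, and
$\alpha=\partial\rho([L,\bar L_n])$ is the value on $L$ of the (real) D'Angelo
one form. Let $K_0=\{\lambda=0\}\subset M$. A direct computation gives
\begin{equation}\label{str}
[L,\bar L]=-i\lambda T+\alpha\bar L-\bar\alpha L,\qquad
[T,L]=\alpha T \pmod{L,\bar L}.
\end{equation}
The $T$-component of the Jacobi identity for $T,L,\bar L$ reads
\begin{equation}\label{jac}
L\bar\alpha-\bar L\alpha=-iT\lambda+O(\lambda).
\end{equation}
Since $\lambda\ge0$, all its first tangential derivatives are $O(\sqrt\lambda)$,
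and hence so is (\ref{jac}). The field $L$ is divergence free and annihilates
$\rho$, so it preserves the measure $\mu$ given by surface measure divided by
$|\nabla\rho|$. Inner products and adjoints on $M$ refer to $\mu$. In
particular, $L^*=-\bar L$.

For real $k$, define
\[
D_k=(\bar L+(k-1)\bar\alpha)(L+k\alpha),\qquad R_k=\tfrac12(D_k+\overline{D_k}).
\]
The operator $R_k$ is real, and (\ref{str}) gives
\begin{equation}\label{DR}
R_k^*=R_{1-k},\qquad
-D_k=-R_k-\tfrac i2\lambda T+\tfrac k2(L\bar\alpha-\bar L\alpha).
\end{equation}
For a positive function $\phi$ we have
\begin{equation}\label{ric}
R_k\phi=\phi\,\Q(L\log\phi+k\alpha),\qquad
\Q(\beta):=\re(\bar L-\bar\alpha)\beta+|\beta|^2 .
\end{equation}
Note that $\Q$ is convex in $\beta$. Replacing $\rho$ by $e^h\rho$ changes $L$
to $e^hL$ and $\alpha$ to $e^h(\alpha+Lh)$ on $M$. Therefore
\begin{equation}\label{gauge}
R_k\quad\text{changes to}\quad e^{(2-k)h}R_k\,e^{kh}.
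\end{equation}
Consequently, the set
\[
I=\{k\in\mathbb{R}\mid R_k\phi<0\text{ on }K_0\text{ for some positive }
\phi\in C^\infty(M)\}
\]
does not depend on $\rho$. It is open, and it is convex by (\ref{ric}). At points
of $K_0$, $R_0f$ is the complex Hessian of $f$ in the direction $L$. Thus a
positive function of the form $\phi_0=\mathrm{const}-|z|^2$ satisfies
\begin{equation}\label{phi0}
-R_0\phi_0\ge c-C\lambda\quad\text{on }M,\qquad c>0.
\end{equation}
Hence $0\in I$, and we may write
\[
I=(-k_-,k_+),\qquad 0<k_\pm\le\infty .
\]

Building on work of Liu ([\ref{Li}]), Yum proved the following ([\ref{Y21}],
Theorem~1.1). $DF(\Omega)$ is the supremum of the $\eta\in(0,1)$ such that, for
some $\rho$ and $k=\eta/(1-\eta)$, one has $R_k1\le0$ on $K_0$. $S(\Omega)$ is the
infimum of the $\eta>1$ for which the same holds with $k=-\eta/(\eta-1)$. (His
$\bar\partial\omega(L,\bar L)$ equals $|\alpha|^2-\bar L\alpha$ on $K_0$.) In view
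of (\ref{gauge}), (\ref{phi0}) and the convexity of $\Q$, this says that
\begin{equation}\label{yum}
k_+=\frac{DF(\Omega)}{1-DF(\Omega)},\qquad
S(\Omega)=\frac{k_-}{k_--1}\quad\text{if }k_->1,
\end{equation}
and $S(\Omega)=\infty$ if $k_-\le1$. So $DF(\Omega)=1$ means $k_+=\infty$, and
$S(\Omega)=1$ means $k_-=\infty$.

\sect{3. NECESSITY OF INDEX ONE}

The interior of $K$ in $M$ is foliated by complex curves. A leaf of this Levi
foliation is called proper if it is locally closed.

\begin{thm}\label{main}
Let $\Omega$ be a smooth bounded pseudoconvex domain in $\mathbb{C}^2$. Assume one of
the following.
\begin{itemize}
\item[(A)] $\dim K<3$.
\item[(B)] $K$ is the closure of a smoothly bounded open subset of $M$, its
boundary $\Gamma$ has finitely many complex tangencies, and the union of the
leaves that are not proper has dimension less than $3$.
\end{itemize}
Then the following are equivalent:
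\begin{itemize}
\item[(i)] $P$ maps $C^\infty(\overline\Omega)$ into itself (Condition R);
\item[(ii)] $P$ and $N_1$ are continuous in $W^s$ for all $s\ge0$;
\item[(iii)] $DF(\Omega)=1$;
\item[(iv)] $S(\Omega)=1$.
\end{itemize}
\end{thm}

The theorem results from an analytic statement, which holds on all domains, and
a geometric one.

\begin{thm}\label{ana}
Let $\Omega$ be any smooth bounded pseudoconvex domain in $\mathbb{C}^2$.
\begin{itemize}
\item[(a)] $P$ is continuous in $W^s(\Omega)$ for $0\le s<(k_++k_-)/2$.
\item[(b)] Suppose that $k_+$ is finite and $k_+<k_-+1$. Then for every $s>k_+$
there is $f\in C^\infty(\overline\Omega)$ with $Pf\notin W^s(\Omega)$.
\end{itemize}
\end{thm}

\begin{thm}\label{geo}
Suppose that $k_-$ is finite.
\begin{itemize}
\item[(a)] If $k_+>k_-$, then $\dim K\ge\min\{3,\,2+k_+-k_-\}$.
\item[(b)] If (B) holds, then $k_+<k_-+1$.
\end{itemize}
\end{thm}

\begin{cor}\label{sharp}
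Suppose that $\dim K\le2$, and set $s_0=DF(\Omega)/(1-DF(\Omega))$. Then $P$ is
continuous in $W^s(\Omega)$ for $0\le s<s_0$. For $s>s_0$, it does not even map
$C^\infty(\overline\Omega)$ into $W^s(\Omega)$.
\end{cor}

Some comments are in order before we turn to the proofs.

\begin{rem}
The implication (iii)$\Rightarrow$(ii) is the theorem of Liu and Straube, and needs
neither (A) nor (B). What is new is that (i) implies the other statements. In
particular, under (A) or (B), Condition~R implies that $\overline\Omega$ has a
Stein neighborhood basis, by (iv). Hypothesis (A) asks for no smoothness of $K$.
Hypothesis (B) covers the patches with closed leaves in [\ref{SS}], Theorem~1,
and it also allows leaves that spiral towards other leaves.
\end{rem}

\begin{rem}
Under (A) or (B), Condition~R fails as soon as $M$ contains a complex curve on
which the D'Angelo form is not exact. For a leaf of the Levi foliation, this
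means nontrivial infinitesimal holonomy (see [\ref{SS}]). Christ's theorem is a
special case.

Indeed, the D'Angelo form is closed on the curve ([\ref{BS93}]). Let $k\in I$,
with corresponding function $\phi$, and let $\omega$ be $d\log\phi$ plus $k$ times
this form. Locally on the curve, $\omega=du$, and (\ref{ric}) says
$u_{\zeta\bar\zeta}+|u_\zeta|^2<0$ in a holomorphic coordinate $\zeta$. Multiplying
by the square of a cutoff function and integrating by parts bounds $\omega$ in
$L^2_{\rm loc}$, independently of $k$. So each period of $\omega$ is bounded
independently of $k$, and a nonzero period forces $k_+<\infty$.
\end{rem}

\begin{rem}
The function $\bar\alpha=\partial\rho([L_n,\bar L])$ is the commutator component
that is required to be small in [\ref{BS93}] and [\ref{SS}]. By
Theorem~\ref{main} and inequality (\ref{hardy}) below, under (A) or (B),
Condition~R provides normal fields for which this component is arbitrarily
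small in an integrated sense. Estimates of this integrated type are the basis
of [\ref{LS}]. In this sense, vector fields that commute approximately with
$\bar\partial$ are necessary for regularity.
\end{rem}

\begin{rem}
On an arbitrary domain in $\mathbb{C}^2$, Theorems~\ref{ana} and \ref{geo} show that
Condition~R can hold with $DF(\Omega)<1$ only if $k_+\ge k_-+1$ and $\dim K=3$.
We do not decide this remaining case, which may include patches with locally
dense leaves. We also make no claim about the endpoint $s=s_0$ in
Corollary~\ref{sharp}, or about domains in $\mathbb{C}^n$, $n\ge3$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{sharp}]
Under (A) or (B), Theorem~\ref{geo} shows that $k_+<k_-+1$ whenever $k_-$ is
finite. Hence either $k_+=k_-=\infty$, or $k_+$ is finite and less than $k_-+1$.

In the first case, (iii) and (iv) hold, and $P$ is continuous in all $W^s$ by
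Theorem~\ref{ana}(a). In $\mathbb{C}^2$, this is equivalent to the same property
of $N_1$ ([\ref{BS90}]; the problem for $(0,2)$-forms is elliptic). So (i) and (ii)
hold as well. In the second case, (iii) fails, and (i) and (ii) fail by
Theorem~\ref{ana}(b). Then $k_-$ is finite by Theorem~\ref{ana}(a), so (iv) fails
too.

If $\dim K\le2$, then $k_+\le k_-$ by Theorem~\ref{geo}(a). Strict inequality
would make the two parts of Theorem~\ref{ana} contradict each other. So
$k_-=k_+=s_0$, and the corollary follows from Theorem~\ref{ana}.
\end{proof}

\sect{4. ESTIMATES ON THE BOUNDARY}

Fix numbers $0<a<k_+$ and $0<b<k_-$, and put $r=(a+b)/2$. Let $\phi_a$ and
$\phi_{-b}$ be functions showing that $a,-b\in I$. Choose $h$ so that
$e^{-ah}\phi_a=e^{bh}\phi_{-b}$, call this function $\phi$, and replace $\rho$ by
$e^h\rho$. By (\ref{gauge}) and convexity,
\begin{equation}\label{adapt}
R_k\phi<0\quad\text{on }K_0,\qquad -b\le k\le a .
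\end{equation}
We use this defining function from now on. Set
\[
G=L+\alpha/2,\qquad \E(u)=\tfrac12\big(\|Gu\|^2+\|\bar Gu\|^2\big).
\]
Then, with $c>0$,
\begin{equation}\label{hardy}
\E(u)\ge r^2\|\alpha u\|^2+c\|u\|^2-C(\lambda u,u),\qquad u\in C^\infty(M).
\end{equation}
It suffices to check this for real $u$. For any smooth $\beta$, integration by
parts gives
\[
0\le\|Gu-\beta u\|^2=\E(u)+\int\Q(\beta)u^2\,d\mu .
\]
Take $\beta=L\log\phi+\frac12(a-b)\alpha$. By (\ref{ric}) and (\ref{adapt}),
\[
\Q(\beta)+r^2|\alpha|^2=\frac{R_a\phi+R_{-b}\phi}{2\phi}\le-c+C\lambda,
\]
which proves (\ref{hardy}).

We next set up the function spaces. Write $L=X_1+iX_2$ and
\[
\Delta=X_1^*X_1+X_2^*X_2+T^*T,\qquad \Lambda_t=(t^2+\Delta)^{1/2}\ \ (t\ge1),
\qquad \Lambda=\Lambda_1 .
\]
Let $H^s$ be the Sobolev spaces on $M$, with norms $\|\cdot\|_s$, and let
\[
\X^s=\{u\in H^s\mid Lu,\bar Lu\in H^s\},\qquad
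\Y^s=H^s+LH^s+\bar LH^s=(\X^{-s})'.
\]
The class $\Psi^j$ of pseudodifferential operators of order $j$ maps $\X^s$ to
$\X^{s-j}$ and $\Y^s$ to $\Y^{s-j}$. The smooth functions $e^{-\Delta/j}u$ converge
to $u$ in each of these spaces. Denote the principal symbol of $\Lambda$ by $|\xi|$.
The characteristic set $\Sigma$ of $L$ consists of two rays $\Sigma_\pm$ over each
point, and on $\Sigma_\pm$ the symbol of $-iT$ is $\pm|\xi|$. A classical operator in
$\Psi^j$ whose principal symbol vanishes on $\Sigma$ has the form
$Q_1L+Q_2\bar L+Q_3$ with $Q_i\in\Psi^{j-1}$.

Call an operator {\em small\/} if it is a finite sum of terms $Q\gamma$, $Q'L$,
$Q'\bar L$ and $Q'$, where $Q\in\Psi^0$, $Q'\in\Psi^{-1}$, and $\gamma$ is a smooth
function with $|\gamma|^2\le C\lambda$. This class is stable under taking adjoints,
under multiplication by $\Psi^0$, and under conjugation by powers of $\Lambda$.
Call an operator {\em negligible\/} if it maps $\X^s$ continuously to $\Y^{s+1/2}$ for
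all $s$. We write $\equiv$ for equality modulo negligible operators. By
interpolation, a negligible operator $J$ satisfies, for all $\vp>0$ and $N$,
\begin{equation}\label{negl}
|(Jv,v)|\le C\|v\|_{\X^{-1/2}}\nx v\le\vp\nx v^2+C_{\vp,N}\|v\|_{-N}^2 .
\end{equation}

\begin{lem}\label{small}
The operator $\lambda\Lambda$ maps $\X^s$ to $\Y^s$. A small operator is
negligible, and so are its products, in either order, with any operator in
$L+\Psi^0$ or $\bar L+\Psi^0$.
\end{lem}

\begin{proof}
We can write $\lambda\Lambda=Q\lambda T+Q_1L+Q_2\bar L+Q_3$ with coefficients in
$\Psi^0$. By (\ref{str}), $\lambda T$ maps $\X^s$ to $\Y^s$. This gives the first
claim. If $|\gamma|^2\le C\lambda$, then
\[
\|\gamma u\|_{1/2}^2\le C(\Lambda^{1/2}\lambda\Lambda^{1/2}u,u)+C\|u\|^2\le C\nx u^2 .
\]
After conjugating by $\Lambda^s$, we see that small operators map $\X^s$ to
$H^{s+1/2}$. By duality, they map $H^s$ to $\Y^{s+1/2}$. The remaining claims follow.
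\end{proof}

The operators to be studied are
\[
A_k=-R_k+\tfrac12\lambda\Lambda_t:\ \X^s\to\Y^s .
\]
The parameter $t$ is fixed, and constants may depend on it. Its value will matter
only in section~6. Each $A_k$ is real, and it is elliptic off $\Sigma$. We have
$\Lambda_t-\Lambda\in\Psi^{-1}$. Also, commutators of $\lambda$ with functions of
$\Lambda$ involve, to leading order, a first derivative of $\lambda$. Therefore
\begin{equation}\label{lam}
\lambda\Lambda_t\equiv\Lambda_t\lambda\equiv\Lambda^{1/2}\lambda\Lambda^{1/2}\ge0,
\qquad A_k^*\equiv A_{1-k}.
\end{equation}

We will conjugate by operators $m=m(\Lambda)$, where
\[
m(x)=x^p(1+\delta x)^{-p'},\qquad 0<\delta\le1,\quad p,p'\in\mathbb{R}.
\]
The function $\kappa(x)=xm'(x)/m(x)$ takes its values between $p$ and $p-p'$. The
symbols $m(|\xi|)^{\pm1}$ satisfy the usual estimates relative to the weights
$m(|\xi|)^{\pm1}$, uniformly in $\delta$. So the symbolic calculus applies with
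uniform bounds ([\ref{Ho}], chapter~XVIII), and all error terms below are uniform
in $\delta$. By (\ref{str}), the principal symbol of $[\Lambda^2,L]$ equals
$2\alpha|\xi|^2$ on $\Sigma$. Hence $\Lambda^{-1}[\Lambda,L]-\alpha$ is small. Since
$[m,L]m^{-1}=\kappa(\Lambda)\Lambda^{-1}[\Lambda,L]$ modulo $\Psi^{-1}$, we obtain
\begin{equation}\label{conj}
mLm^{-1}=L+\alpha\kappa(\Lambda)+\text{small},
\end{equation}
together with the complex conjugate formula. In the same way,
$m\lambda\Lambda_tm^{-1}\equiv\lambda\Lambda_t$. In particular,
\begin{equation}\label{shift}
\Lambda^pA_k\Lambda^{-p}\equiv A_{k+p}.
\end{equation}

\begin{lem}\label{gard}
Uniformly in $\delta$, and for $v\in\X^0$,
\begin{equation}\label{g1}
\re(mA_km^{-1}v,v)\ge c\nx v^2-C\|v\|^2 .
\end{equation}
If $|k-\frac12+\kappa|\le r$, then for every $N$,
\begin{equation}\label{g2}
\re(mA_km^{-1}v,v)\ge c\nx v^2-C_N\|v\|_{-N}^2 .
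\end{equation}
\end{lem}

\begin{proof}
We have $-D_k=(G-(k-\frac12)\alpha)^*(G+(k-\frac12)\alpha)$. Let
$V=k-\frac12+\kappa(\Lambda)$. By (\ref{conj}) and Lemma~\ref{small},
\[
-mD_km^{-1}\equiv(G-\alpha V)^*(G+\alpha V).
\]
The real part of the quadratic form on the right is $\|Gv\|^2-\|\alpha Vv\|^2$.
Moreover $\|\alpha Vv\|\le\|V\|\,\|\alpha v\|+C\|v\|_{-1}$. Treat $\overline{D_k}$ in
the same way, and use (\ref{lam}) and (\ref{negl}). The result is
\[
\re(mA_km^{-1}v,v)\ge\E(v)-\|V\|^2\|\alpha v\|^2-\vp\nx v^2-C_{\vp,N}\|v\|_{-N}^2 .
\]
The first two terms on the right are at least $c\nx v^2-C\|v\|^2$, which gives
(\ref{g1}). If $\|V\|\le r$, they are also at least $c\|v\|^2-C(\lambda v,v)$, by
(\ref{hardy}). A convex combination of the two bounds gives (\ref{g2}), because
$\lambda$ is negligible.
\end{proof}

Taking $m=\Lambda^s$ and applying the Lax--Milgram lemma, we get the first two of
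the following statements.
\begin{itemize}
\item[(F1)] For all $k$ and $s$, $A_k+\tau:\X^s\to\Y^s$ is invertible when $\tau$ is large.
\item[(F2)] If $|k-\frac12+s|\le r$, then $A_k:\X^s\to\Y^s$ is Fredholm of index zero.
\item[(F3)] If $-r\le s'\le s\le r$, $u\in\X^{s'}$ and $A_{1/2}u\in\Y^s$, then $u\in\X^s$.
\end{itemize}
For (F3), apply (\ref{g2}) to $v=mu$ with $m(x)=x^s(1+\delta x)^{s'-s}$, and let
$\delta\to0$.

The next lemma says that for embedding purposes, the spaces $\X^s$ behave like
Sobolev spaces in one variable.

\begin{lem}\label{emb}
Let $2\le q\le\infty$ and $\theta>\frac12-\frac1q$. Then $\X^s$ embeds in the Besov space
$B^{s-\theta}_{q,\infty}(M)$. In particular, $\X^s\subset L^q$ for $s>\frac12-\frac1q$, and
$\X^s\subset C(M)$ for $s>\frac12$.
\end{lem}

\begin{proof}
We may assume that $s=0$ and that $u$ is supported in a chart
$(y,x)\in\mathbb{R}^2\times\mathbb{R}$ in which $X_1,X_2$ have the same span as real fields
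$X_j'=\partial/\partial y_j+c_j\,\partial/\partial x$. Let $F(y)=\|u(y,\cdot)\|_{L^2(dx)}$.
Integration by parts in $x$ gives
\[
|\partial F/\partial y_j|\le\|X_j'u(y,\cdot)\|_{L^2(dx)}+CF .
\]
So $F\in H^1(\mathbb{R}^2)$, and $u\in L^p_yL^2_x$ for all $2\le p<\infty$. By H\"older's
inequality, the Littlewood--Paley pieces of $u$ satisfy
$\|u_j\|_{L^\infty}\le C_p2^{j(1/2+2/p)}\nx u$. Interpolate with
$\|u_j\|_{L^2}\le C\|u\|$, and take $p$ large.
\end{proof}

Fix a classical operator $\chi\in\Psi^0$ that equals the identity microlocally near
$\Sigma_+$ and vanishes microlocally near $\Sigma_-$. Fix a second such operator
$\chi_1$ that equals the identity near the microsupport of $\chi$. The principal
symbol of $(-iT-\Lambda)\chi_1$ vanishes on $\Sigma$, so Lemma~\ref{small} gives
\begin{equation}\label{cone}
-i\lambda T\chi_1\equiv\lambda\Lambda\chi_1 .
\end{equation}
The following lemma holds at every Sobolev level. Its proof is a microlocal
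version of Kohn's method of weights ([\ref{K73}], [\ref{K86}]).

\begin{lem}\label{first}
Let $D\in L+\Psi^0$ and $s\in\mathbb{R}$. If $u$ is a distribution with $Du\in H^s$, then
$\chi u\in\X^s$. Moreover,
$\|\chi u\|_{\X^s}\le C_N(\|Du\|_s+\|u\|_{-N})$ for every $N$.
\end{lem}

\begin{proof}
By ellipticity, $u$ is microlocally in $H^{s+1}$ off $\Sigma$, so $D\chi u\in H^s$. Let
$G_\tau=e^{-\tau\phi_0}Le^{\tau\phi_0}$. From (\ref{str}),
\[
[G_\tau^*,G_\tau]=-i\lambda T-\alpha G_\tau^*-\bar\alpha G_\tau-2\tau R_0\phi_0 .
\]
Put $v=e^{-\tau\phi_0}m\chi u$, where $m(x)=x^s(1+\delta x)^{-p'}$ and $p'$ is so large that
$v\in H^1$. In what follows, $C$ is independent of $\tau$ and $\delta$, and $C_\tau$ is
independent of $\delta$. As $\delta\to0$, the function $(1-\chi_1)v$ stays bounded in
$C^\infty$, and $\|v\|_{-N}$ stays bounded if $N$ is large. By (\ref{cone}), (\ref{lam})
and (\ref{negl}),
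\[
\re(-i\lambda Tv,v)-C\tau(\lambda v,v)\ge-\vp\nx v^2-C_{\tau,\vp}.
\]
Now use $\|G_\tau v\|^2=\|G_\tau^*v\|^2+([G_\tau^*,G_\tau]v,v)$ and (\ref{phi0}) to get
\[
\|G_\tau^*v\|^2+(c\tau-C)\|v\|^2\le C\|G_\tau v\|^2+\vp\nx v^2+C_{\tau,\vp}.
\]
On the other hand, $mDm^{-1}=L+Q_\delta$ with $Q_\delta$ bounded in $\Psi^0$. Hence
\[
G_\tau v=e^{-\tau\phi_0}mD\chi u-e^{-\tau\phi_0}Q_\delta\, e^{\tau\phi_0}v .
\]
Conjugation by $e^{\tau\phi_0}$ changes $Q_\delta$ only by an operator of order $-1$, so
$\|G_\tau v\|\le C\|v\|+C_\tau$. Choose first $\tau$ large, then $\vp$ small. Then $\nx v$ is
bounded as $\delta\to0$, and so $\chi u\in\X^s$. The estimate follows from the closed
graph theorem.
\end{proof}

\sect{5. THE BERGMAN PROJECTION}

We use three standard facts.

First, let $E$ be the Poisson extension operator. For $s\ge0$, it is an isomorphism
from $H^{s-1/2}$ onto the harmonic functions in $W^s(\Omega)$, and its adjoint maps
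$W^s(\Omega)$ to $H^{s+1/2}$. The operator $B=E^*E$ is a positive, invertible, classical
elliptic operator of order $-1$. If adjoints are taken with respect to surface
measure, its principal symbol is $1/(2|\xi|_{\rm eucl})$ ([\ref{BdM}], [\ref{En}]). With
respect to $\mu$, the symbol is $|\nabla\rho|/(2|\xi|_{\rm eucl})$.

Second, for $f\in H^{-1/2}$, the function $Ef$ is holomorphic if and only if
$\bar Lf=0$. This is the Bochner--Hartogs theorem for distributions
([\ref{St84}]); note that $M$ is connected.

Third, $\bar L$ has closed range in $L^2(M)$ ([\ref{BSh}], [\ref{K86}]). Thus the
$L^2$-distance from a smooth $f$ to the kernel of $\bar L$ is at most $C\|\bar Lf\|$.

Set $U=EB^{-1/2}$ and $Z=B^{1/2}\bar LB^{-1/2}$, and let $\Pi$ be the orthogonal
projection of $L^2(M)$ onto the kernel of $Z$. Then $U$ is an isometry of $L^2(M)$
onto the harmonic functions in $L^2(\Omega)$, and
\[
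P=U\Pi U^*,\qquad \Pi=U^*PU .
\]
It therefore suffices to prove Theorem~\ref{ana} with $\Pi$, $H^s$ and $C^\infty(M)$ in
place of $P$, $W^s(\Omega)$ and $C^\infty(\overline\Omega)$.

Suppose that $g\in L^2(M)$ and $\Pi g=0$. For smooth $v$, apply the third fact to
$B^{-1/2}v$. This gives $|(g,v)|\le C\|g\|\,\|Zv\|_{1/2}$. By the Hahn--Banach theorem,
there is a distribution $u$ such that
\begin{equation}\label{solve}
g=Z^*u,\qquad \|u\|_{-1/2}\le C\|g\| .
\end{equation}

\begin{lem}\label{red}
$(ZZ^*-A_{1/2})\chi_1$ is negligible.
\end{lem}

\begin{proof}
The field $T$ is orthogonal to the complex tangent space and has Euclidean length
$2/|\nabla\rho|$. So on $\Sigma$, the principal symbol of $B$ equals $1/|\xi|$. Thus
$B^{1/2}=\Lambda^{-1/2}Q$, where $Q$ is invertible and
$Q=1+Q_1L+Q_2\bar L+Q_3$ with $Q_i\in\Psi^{-1}$. The commutator $[Q,\bar L]$ is small,
because $Q_1[L,\bar L]$ is small by (\ref{str}). With (\ref{conj}), we conclude that
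\[
Z=\bar L-\bar\alpha/2+\text{small}=-G^*+\text{small}.
\]
Hence $ZZ^*\equiv G^*G=-D_{1/2}$. Now apply (\ref{DR}), (\ref{jac}) and (\ref{cone}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ana}(a)]
Since $r$ can be taken arbitrarily close to $(k_++k_-)/2$, it suffices to show that
$\Pi H^s\subset H^s$ for $0\le s\le r$. Continuity then follows from the closed graph
theorem. Let $\psi\in H^s$ and $g=\psi-\Pi\psi$. By ellipticity, and by
Lemma~\ref{first} applied to $\overline{\Pi\psi}$, the wave front set of $\Pi\psi$ lies in
$\Sigma_+$. So $g$ is microlocally in $H^s$ off $\Sigma_+$.

Write $g=Z^*u$ as in (\ref{solve}). Then $\chi u\in\X^0$ by Lemma~\ref{first}, and $u$ is
microlocally in $H^{s+1}$ off $\Sigma$. The commutator $[ZZ^*,\chi]$ has order one and is
microsupported off $\Sigma$. Therefore
\[
ZZ^*\chi u=\chi Z\psi+[ZZ^*,\chi]u\in\Y^s .
\]
If $\chi u\in\X^{s'}$ with $0\le s'<s$, then Lemma~\ref{red} gives
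$A_{1/2}\chi u\in\Y^{s''}$, where $s''=\min\{s,s'+\frac12\}$. By (F3), $\chi u\in\X^{s''}$. After
finitely many steps, $\chi u\in\X^s$. Thus $\chi g\in H^s$, and so $g\in H^s$.
\end{proof}

The next lemma describes how regularity of $\Pi$ on smooth functions will be used.

\begin{lem}\label{dual}
Let $s\ge r$, and suppose that $\Pi C^\infty(M)\subset H^s$. Let $w\in\X^{-s}$ be real, with
wave front set in $\Sigma$. If $A_{1/2}w\in\Y^{-r}$ and $w\in\X^{-r-1/2}$, then $w\in\X^{-r}$.
\end{lem}

\begin{proof}
Let $w^+=\chi w$. Its wave front set lies in $\Sigma_+$. Modulo smooth functions,
$w=w^++\overline{w^+}$ and $A_{1/2}w^+=\chi A_{1/2}w$. By Lemma~\ref{red},
$F:=ZZ^*w^+$ belongs to $\Y^{-r}$.

Given $\psi\in C^\infty(M)$, write $\psi-\Pi\psi=Z^*u$ as in (\ref{solve}). By hypothesis,
$Z^*u\in H^s$, so $\chi u\in\X^s$ by Lemma~\ref{first}. The same lemma and the
continuity of $\Pi$ in $H^r$ give
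\[
\|\chi u\|_{\X^r}+\|u\|_{-1/2}\le C\|\psi\|_r .
\]
The smooth functions $w_j=e^{-\Delta/j}w^+$ converge to $w^+$ in $\X^{-s}$, and
microlocally in $C^\infty$ off $\Sigma_+$. Since $(Z^*w_j,\Pi\psi)=0$,
\[
(Z^*w^+,\psi)=\lim_{j\to\infty}(ZZ^*w_j,u)=(F,\chi u)+((1-\chi^*)F,u).
\]
The passage to the limit is justified because $ZZ^*w_j\to F$ in $\Y^{-s}$ and
$\chi u\in\X^s$. The function $(1-\chi^*)F$ is smooth, so the right-hand side is
bounded by $C\|\psi\|_r$. Hence $Z^*w^+\in H^{-r}$. By Lemma~\ref{first}, $w^+\in\X^{-r}$,
and so $w\in\X^{-r}$.
\end{proof}

\sect{6. POSITIVE MEASURES AND THE FAILURE OF CONDITION R}

The semigroup $e^{-\tau\Delta}$ preserves positivity. By subordination, so do
$\Lambda^{-p}$ and $(1+\delta\Lambda)^{-p}$ for $p\ge0$. Also,
\[
\Lambda_tu=\frac1{2\sqrt\pi}\int_0^\infty\big(u-e^{-\tau t^2}e^{-\tau\Delta}u\big)\,\tau^{-3/2}\,d\tau .
\]
Since $\lambda\ge0$, we obtain the following maximum principle.
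\begin{itemize}
\item[(MP)] If $u\in C^2(M)$, $u\ge0$ and $u(x)=0$, then $\Lambda_tu(x)\le0$ and $A_ku(x)\le0$.
\end{itemize}
We identify measures with distributions by means of $\mu$.

\begin{lem}\label{meas}
Let $\nu$ be a positive measure such that $\int A_ku\,d\nu\le0$ for all smooth $u\ge0$.
Then $\nu\in\X^{-1/2-\vp}$ for every $\vp>0$. If $k<0$, $0<\sigma\le\frac12$ and
$\sigma\ge\frac12-k-r$, then $\nu\in\X^{-\sigma}$.
\end{lem}

\begin{proof}
Let $\sigma_1=\frac12+\vp$, $m(x)=x^{-\sigma_1}(1+\delta x)^{-4}$ and $v=m\nu$. The function
$u=m^2\nu$ is nonnegative and belongs to $H^6$. Approximating it by $e^{-\Delta/j}u$, we get
\begin{equation}\label{test}
(m^{-1}A_km\,v,v)=(A_ku,\nu)\le0 .
\end{equation}
By (\ref{g1}), applied with $m^{-1}$ in place of $m$,
\[
\nx v^2\le C\|v\|^2\le C\nx v\|v\|_{\Y^0}.
\]
Lemma~\ref{emb} shows that $\nu\in\Y^{-\sigma_1}$, so $\|v\|_{\Y^0}$ is bounded as $\delta\to0$.
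Hence $\nu\in\X^{-\sigma_1}$.

For the second claim, take $\vp\le-k$ and $m(x)=x^{-\sigma}(1+\delta x)^{\sigma-\sigma_1}$. Now
$v=m\nu\in\X^0$ and $0\le u=m^2\nu\in\X^{\sigma_1}$, so (\ref{test}) holds again. The function
$\kappa$ associated with $m^{-1}$ lies between $\sigma$ and $\sigma_1$. Therefore
$-r\le k-\frac12+\kappa\le0$, and (\ref{g2}) bounds $\nx v$ uniformly in $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ana}(b)]
The proof has four steps. We choose the parameters, construct a measure $\nu$ that
annihilates the range of some $A_k$, show that $\nu$ is singular, and apply
Lemma~\ref{dual}.

\smallskip
{\em Step 1.} Because $k_+<k_-+1$, we can choose $b\in(0,k_-)$ so that
$d:=k_+-b$ lies in $(0,1)$. Let
\[
0<\eta<\min\{b,\ d(1-d)/2\},\qquad a=k_+-\eta,\qquad q=1+1/d .
\]
Then $r=k_+-(d+\eta)/2$. Choose $\rho$ and $\phi$ as in (\ref{adapt}).

Since $0\le\sqrt{t^2+x}-t\le x/2t$, we have $(\Lambda_t-t)f\to0$ uniformly as $t\to\infty$, for
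every smooth $f$. So, up to errors that tend to zero uniformly,
$A_j\phi=-R_j\phi+\frac t2\lambda\phi$ and $A_{1+b}^*\phi=-R_{-b}\phi+\frac t2\lambda\phi$. By
(\ref{adapt}), we can fix $t$ so large that on all of $M$,
\begin{equation}\label{super}
A_j\phi>0\quad(-b\le j\le a),\qquad A_{1+b}^*\phi>0 .
\end{equation}

\smallskip
{\em Step 2.} Let $I_t$ be the set of $j$ for which $A_j\psi>0$ on $M$ for some
smooth $\psi>0$. This set is open, contains $a$, and is contained in $I$. Hence
$k:=\sup I_t$ satisfies
\[
a<k\le k_+,\qquad k\notin I_t .
\]
We claim that no real smooth $u$ has $A_ku>0$ on $M$. Otherwise $A_ju>0$ for some
$j\in I_t$ close to $k$; let $\psi$ be the corresponding function. If $u$ were not
positive, then for some $c\ge0$, the function $u+c\psi$ would be nonnegative and have a
zero. As $A_j(u+c\psi)>0$, this contradicts (MP). So $u>0$, which contradicts
$k\notin I_t$.

The range of $A_k$ on real smooth functions thus misses the open cone of positive
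functions in $C(M)$. The Hahn--Banach theorem gives a probability measure $\nu$ with
\begin{equation}\label{null}
A_k^*\nu=0 .
\end{equation}
By ellipticity, the wave front set of $\nu$ lies in $\Sigma$. By Lemma~\ref{meas},
$\nu\in\X^{-1/2-\vp}$ for all $\vp>0$.

\smallskip
{\em Step 3.} Set $\sigma=r+\frac12-k$. We show that
\begin{equation}\label{sing}
\nu\notin\X^{-\sigma}.
\end{equation}
By the choice of $\eta$,
\[
\frac12-\sigma\le\frac{d+\eta}2<\frac d{1+d}=\frac1q<\frac12 .
\]
So $\sigma>0$, and $\X^\sigma\subset L^q$ by Lemma~\ref{emb}. Define $k_1$ by
$qk-(q-1)k_1=1+b$, that is, $k_1=k-d(1+b-k)$. This expression increases with $k$, so
\[
0<b-\eta\le a-d(1-d+\eta)\le k_1\le k_+-d(1-d)\le a .
\]
By (\ref{super}), $A_{k_1}\phi\ge c\phi$ for some $c>0$.

For real $u\in C^2(M)$, let $F=|u|^q\phi^{1-q}$. Then $F\in C^2(M)$, and
\begin{equation}\label{kato}
A_{1+b}F\le q|u|^{q-2}u\,\phi^{1-q}A_ku-(q-1)|u|^q\phi^{-q}A_{k_1}\phi .
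\end{equation}
At zeros of $u$, this is (MP). At other points, we treat the two parts of $A$
separately. For the differential part, use (\ref{ric}), the convexity of $\Q$, and
the identity
\[
L\log|u|+k\alpha=\tfrac1q\big(L\log F+(1+b)\alpha\big)+\tfrac{q-1}q\big(L\log\phi+k_1\alpha\big).
\]
For the nonlocal part, note that $|u|^q\phi^{1-q}$ is convex and homogeneous of degree
one in $(u,\phi)$. Let $c_1,c_2$ be its partial derivatives at $(u(x),\phi(x))$. Then
$F-c_1u-c_2\phi$ is nonnegative and vanishes at $x$. So by (MP),
$\Lambda_tF\le c_1\Lambda_tu+c_2\Lambda_t\phi$ at $x$. This proves (\ref{kato}).

Integrate (\ref{kato}) against $\phi\,d\mu$. The left-hand side gives
$(F,A_{1+b}^*\phi)\ge0$. Hence, with $c'=c(q-1)/q$,
\[
c'\int|u|^q\phi^{2-q}\,d\mu\le\int|u|^{q-2}u\,(A_ku)\,\phi^{2-q}\,d\mu .
\]
Denote the norm of $L^q(\phi^{2-q}d\mu)$ by $\|\cdot\|_*$. H\"older's inequality gives
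\begin{equation}\label{lq}
(\tau+c')\|u\|_*\le\|(A_k+\tau)u\|_*,\qquad \tau>0 .
\end{equation}

Now let $u\in\X^\sigma$ be real, with $A_ku=0$. Fix $\tau$ so large that (F1) holds for
$s=0$ and $s=4$. Choose real smooth $f_j$ converging to $u$ in $L^q$, and put
$u_j=\tau(A_k+\tau)^{-1}f_j$. Then $u_j\in\X^4\subset C^2(M)$, and
$u_j\to\tau(A_k+\tau)^{-1}u=u$ in $\X^0$. By (\ref{lq}) and Fatou's lemma,
$(\tau+c')\|u\|_*\le\tau\|u\|_*$. So $u=0$.

Thus $A_k:\X^\sigma\to\Y^\sigma$ is injective. As $k-\frac12+\sigma=r$, it is surjective by
(F2). Hence $A_kC^\infty(M)$ is dense in $\Y^\sigma$, and no nonzero element of $\X^{-\sigma}$
satisfies (\ref{null}). This proves (\ref{sing}).

\smallskip
{\em Step 4.} Let $s>k_+$, and take $0<\vp\le\min\{\sigma,\,s-k_+\}$. The distribution
$w=\Lambda^{k-1/2}\nu$ is real, and its wave front set lies in $\Sigma$. By Step~2,
\[
w\in\X^{-k-\vp}\subset\X^{-s}\cap\X^{-r-1/2}.
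\]
By (\ref{lam}) and (\ref{shift}), $\Lambda^{k-1/2}A_k^*\Lambda^{1/2-k}\equiv A_{1/2}$. So
(\ref{null}) gives
\[
A_{1/2}w\in\Y^{1/2-k-\vp}\subset\Y^{-r}.
\]
If $\Pi$ mapped $C^\infty(M)$ into $H^s$, Lemma~\ref{dual} would give $w\in\X^{-r}$. This is
the same as $\nu\in\X^{-\sigma}$, and contradicts (\ref{sing}).
\end{proof}

\sect{7. THE SIZE OF $K$ AND THE LEVI FOLIATION}

It remains to prove Theorem~\ref{geo}. We now work at the other endpoint of $I$. Let
$k=-k_-$, and let $\mathcal{S}$ be the set of probability measures $\nu$ on $K_0$ such that
\begin{equation}\label{sub}
\int R_ku\,d\nu\ge0\qquad\text{for all smooth }u\ge0 .
\end{equation}
The set $\mathcal{S}$ is convex and weak-$*$ compact. Since $k\notin I$, the convex cone
$\{-R_ku\mid u>0\}$ misses the open cone of positive functions in $C(K_0)$. So
$\mathcal{S}$ is not empty, by the Hahn--Banach theorem. By (\ref{gauge}), a change of
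defining function multiplies the solutions of (\ref{sub}) by a smooth positive
function. This does not affect membership in $\X^s$.

\begin{proof}[Proof of Theorem~\ref{geo}(a)]
Let $\nu\in\mathcal{S}$ and
\[
\max\{0,\ \tfrac12(1+k_--k_+)\}<\sigma<\tfrac12 .
\]
We can choose $a$ and $b$ so that $r\ge k_-+\frac12-\sigma$. On $K_0$ we have $A_ku=-R_ku$.
So Lemma~\ref{meas} applies, and
\begin{equation}\label{reg}
\nu\in\X^{-\sigma}\subset H^{-\sigma}.
\end{equation}
Thus the energy $\iint|x-y|^{2\sigma-3}d\nu(x)\,d\nu(y)$ is finite, and $\nu$ gives no mass to
sets of dimension less than $3-2\sigma$ ([\ref{Ma}], chapter~8). Letting $\sigma$ decrease, we
see that $\nu$ gives no mass to sets of dimension less than $\min\{3,2+k_+-k_-\}$. This
number exceeds $2$.

At a point of $K_0\setminus K$, $\lambda$ vanishes to finite order. So some derivative of
$\lambda$ vanishes there and has nonzero differential. Hence $K_0\setminus K$ lies in a
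countable union of smooth surfaces, and $\nu(K)=1$. The bound for $\dim K$ follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geo}(b)]
Suppose that $k_+\ge k_-+1$, and let $\nu$ be an extreme point of $\mathcal{S}$. By the proof of
(a), (\ref{reg}) holds for every $\sigma>0$, and $\nu$ gives no mass to sets of dimension
less than $3$. By (B), $\nu$ is carried by the union of the proper leaves in the
interior of $K$. Also, Lemma~\ref{emb} gives $\nu\in B^{-3/4}_{\infty,\infty}$. Testing
against a bump function shows that
\begin{equation}\label{ball}
\text{every ball of radius $\delta$ has $\nu$-measure at most $C\delta^{9/4}$.}
\end{equation}

Let $Y$ be a Borel set that is a union of leaves. We claim that the restriction of
$\nu$ to $Y$ satisfies (\ref{sub}). Let $\Gamma_0$ be the finite set of complex tangencies of
$\Gamma$. Each point of $K\setminus\Gamma_0$ has a neighborhood in $M$ with a smooth coordinate
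$x$ such that $Lx=0$ on $K$, and such that the level sets of $x$ in the interior of $K$
are connected pieces of leaves. At interior points, this is the Frobenius theorem.
At a point of $\Gamma\setminus\Gamma_0$, take a first integral of the line field cut out on
$\Gamma$ by the complex tangent planes. Extend it to be constant along a complex
tangential real vector field transverse to $\Gamma$.

Let $u\ge0$ be supported in such a neighborhood. Since $K$ is the closure of its
interior, $R_k(f(x)u)=f(x)R_ku$ on $K$ for every smooth $f$. Therefore
\[
\int f(x)R_ku\,d\nu\ge0
\]
for smooth $f\ge0$, and hence for bounded Borel functions $f\ge0$. In the interior of
$K$, the indicator function of $Y$ is locally of the form $f(x)$. A partition of unity
now gives $\int_YR_ku\,d\nu\ge0$ for all smooth $u\ge0$ that vanish near $\Gamma_0$. For
general $u\ge0$, cut off in balls of radius $\delta$ around $\Gamma_0$. By (\ref{ball}), the
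error is $O(\delta^{-2}\delta^{9/4})$, which tends to zero. This proves the claim.

The claim applies both to $Y$ and to the union of the remaining leaves. Since $\nu$ is
extreme, $\nu(Y)$ is $0$ or $1$. Take a countable basis of open sets for the interior of
$K$, and apply this to the union of the leaves that meet a given basis element. It
follows that $\nu$-almost all points lie on leaves that meet exactly the same basis
elements, and that therefore have the same closure. A proper leaf is open and dense
in its closure, so two proper leaves with the same closure coincide. Hence $\nu$ is
carried by a single leaf. A leaf has dimension $2$, so this is a contradiction.
\end{proof}

\sect{REFERENCES}

\begin{enumerate}
\item\label{Ba} David Barrett: \ Behavior of the Bergman projection on the
Diederich--Forn\ae ss worm, Acta Math. {\bf 168} (1992), 1--10.

\item\label{BC} Bo Berndtsson and Philippe Charpentier: \ A Sobolev mapping
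property of the Bergman kernel, Math.\ Z. {\bf 235} (2000), 1--10.

\item\label{BSh} Harold P.\ Boas and Mei-Chi Shaw: \ Sobolev estimates for the
Lewy operator on weakly pseudo-convex boundaries, Math.\ Ann. {\bf 274} (1986),
221--231.

\item\label{BS90} Harold P.\ Boas and Emil J.\ Straube: \ Equivalence of
regularity for the Bergman projection and the $\bar\partial$-Neumann operator,
Manuscripta Math. {\bf 67} (1990), 25--33.

\item\label{BS93} Harold P.\ Boas and Emil J.\ Straube: \ De Rham cohomology of
manifolds containing the points of infinite type, and Sobolev estimates for the
$\bar\partial$-Neumann problem, J.\ Geom.\ Anal. {\bf 3} (1993), 225--235.

\item\label{BdM} Louis Boutet de Monvel: \ Boundary problems for
pseudo-differential operators, Acta Math. {\bf 126} (1971), 11--51.

\item\label{Ch} Michael Christ: \ Global $C^\infty$ irregularity of the
$\bar\partial$-Neumann problem for worm domains, J.\ Amer.\ Math.\ Soc. {\bf 9}
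(1996), 1171--1185.

\item\label{En} Miroslav Engli\v s: \ Toeplitz operators and weighted Bergman
kernels, J.\ Funct.\ Anal. {\bf 255} (2008), 1419--1457.

\item\label{Ga} Lucy Garnett: \ Foliations, the ergodic theorem and Brownian
motion, J.\ Funct.\ Anal. {\bf 51} (1983), 285--311.

\item\label{Ha} Phillip S.\ Harrington: \ Global regularity for the
$\bar\partial$-Neumann operator and bounded plurisubharmonic exhaustion
functions, Adv.\ Math. {\bf 228} (2011), 2522--2551.

\item\label{Ho} Lars H\"ormander: \ The Analysis of Linear Partial Differential
Operators III, Springer, 1985.

\item\label{Ki} Christer O.\ Kiselman: \ A study of the Bergman projection in
certain Hartogs domains, Proc.\ Sympos.\ Pure Math. {\bf 52}, Part 3 (1991),
219--231.

\item\label{K73} J.\ J.\ Kohn: \ Global regularity for $\bar\partial$ on weakly
pseudo-convex manifolds, Trans.\ Amer.\ Math.\ Soc. {\bf 181} (1973), 273--292.

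\item\label{K86} J.\ J.\ Kohn: \ The range of the tangential Cauchy--Riemann
operator, Duke Math.\ J. {\bf 53} (1986), 525--545.

\item\label{K99} J.\ J.\ Kohn: \ Quantitative estimates for global regularity,
Analysis and Geometry in Several Complex Variables (Katata, 1997),
Birkh\"auser, 1999, 97--128.

\item\label{Li} Bingyuan Liu: \ The Diederich--Forn\ae ss index I: for domains
of non-trivial index, Adv.\ Math. {\bf 353} (2019), 776--801.

\item\label{LS} Bingyuan Liu and Emil J.\ Straube: \ Diederich--Forn\ae ss index
and global regularity in the $\bar\partial$-Neumann problem: domains with
comparable Levi eigenvalues, arXiv:2207.14197.

\item\label{Ma} Pertti Mattila: \ Geometry of Sets and Measures in Euclidean
Spaces, Cambridge Univ.\ Press, 1995.

\item\label{Si} Nessim Sibony: \ Levi problem in complex manifolds, Math.\ Ann.
{\bf 371} (2018), 1047--1067.

\item\label{St84} Emil J.\ Straube: \ Harmonic and analytic functions admitting
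a distribution boundary value, Ann.\ Scuola Norm.\ Sup.\ Pisa {\bf 11} (1984),
559--591.

\item\label{St25} Emil J.\ Straube: \ Regularity in the $\bar\partial$-Neumann
problem, D'Angelo forms, and Diederich--Forn\ae ss index, arXiv:2504.03562.

\item\label{SS} Emil J.\ Straube and Marcel K.\ Sucheston: \ Levi foliations in
pseudoconvex boundaries and vector fields that commute approximately with
$\bar\partial$, Trans.\ Amer.\ Math.\ Soc. {\bf 355} (2003), 143--154.

\item\label{Su} Dennis Sullivan: \ Cycles for the dynamical study of foliated
manifolds and complex manifolds, Invent.\ Math. {\bf 36} (1976), 225--255.

\item\label{Y19} Jihun Yum: \ On the Steinness index, arXiv:1804.04304.

\item\label{Y21} Jihun Yum: \ CR-invariance of the Steinness index,
arXiv:1908.01214.
\end{enumerate}

\end{document}
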